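\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Regularity of flat free boundaries for elliptic systems and even singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\subset\R^d$ be a measurable set whose potential, with respect to a strongly elliptic system of any order with constant coefficients, agrees on $\Omega$ with a smooth function. We show that if $\Omega$ is close in measure to a half-space at one sufficiently small scale, then it is locally a $C^{1,\alpha}$ domain. No sign condition, maximum principle or initial regularity of the boundary is used. For Sobolev data the normal vector belongs to $B^{1-1/p}_{p,p}$, the space which governs the Beurling transform on planar domains. We also obtain the optimal regularity of the solution without any hypothesis on $\Omega$.
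\end{abstract}

\section{Introduction}

If $v$ is the logarithmic potential of a planar set $\Omega$, normalized by $\Delta v=\chi_\Omega$, then $4\partial^2v$ is the Beurling transform $\mathcal B\chi_\Omega$. It jumps across $\partial\Omega$, and its smoothness inside $\Omega$ depends on the smoothness of the boundary. Cruz, Mateu and Orobitg \cite{CMO} showed that this single function controls the Sobolev boundedness of $\mathcal B$ on $\Omega$. Cruz and Tolsa \cite{CT} for $n=1$, and Prats \cite{Pra} for all $n$, proved that $\mathcal B\chi_\Omega\in W^{n,p}(\Omega)$ when the normal vector is in $B^{n-1/p}_{p,p}(\partial\Omega)$. Tolsa \cite{Tol} obtained the converse for $n=1$, for domains with small Lipschitz constant.

The converse is a free boundary problem. Indeed, if $v$ agrees on $\Omega$ with a smooth function $\psi$, then $u=\psi-v$ vanishes on $\Omega$ and has smooth Laplacian outside. This is the obstacle problem with no sign condition. For the Laplacian it is well understood through the work of Caffarelli \cite{Caf}, of Caffarelli, Karp and Shahgholian \cite{CKS}, and of Andersson, Lindgren and Shahgholian \cite{ALS}: the Hessian of $u$ is bounded, and the boundary is regular wherever $\Omega$ is thick. Some hypothesis on $\Omega$ is needed, since cusps do occur.

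That theory rests on the maximum principle and on monotonicity formulas. Neither is available for the other even singular integrals found in applications, such as those of anisotropic elasticity or of equations of higher order. For such equations the hodograph method of Kinderlehrer, Nirenberg and Spruck \cite{KNS} gives higher regularity of a boundary already known to be $C^1$. In this article we obtain that initial regularity, for every strongly elliptic system with constant coefficients.

Write $H_{x,e}=\{y:(y-x)\cdot e>0\}$. We say that a measurable set $\Omega$ is \emph{$\delta$-flat at $x$} if
$$\liminf_{r\to0}\ \inf_{|e|=1}\frac{|(\Omega^c\triangle H_{x,e})\cap B(x,r)|}{|B(x,r)|}<\delta .$$
We say that $\Omega$ is \emph{$C^{1,\alpha}$ near $x$} if, in a neighborhood of $x$ and after a rotation, it differs by a null set from the region below the graph of a $C^{1,\alpha}$ function.

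\begin{theorem}\label{thSystems}
Let $A(\partial)=\sum_{|\mu|=2k}A_\mu\partial^\mu$ have real constant $N\times N$ coefficients, with $A(\xi)b\cdot b>0$ for all nonzero $\xi\in\R^d$ and $b\in\R^N$. Let $0<\alpha<1$. There is $\delta>0$ with the following property. Suppose that $U$ is open, $\Omega$ is measurable, $F\in C^\alpha(U;\R^N)$, and $w\in W^{2k,2}_{loc}(U;\R^N)$ satisfies
$$A(\partial)w=F\ \text{ a.e. in }U\setminus\Omega,\qquad w=0\ \text{ a.e. in }U\cap\Omega .$$
Then $w\in W^{2k,\infty}_{loc}(U)$, and $\Omega$ is $C^{1,\alpha}$ near every $x\in U$ at which $F(x)\neq0$ and $\Omega$ is $\delta$-flat. If $\alpha=1-d/p$ and $F\in W^{1,p}(U)$, the normal vector belongs to $B^{1-1/p}_{p,p}$ near such points.
\end{theorem}

The proof does not use that the operator is local, and so it also gives a converse to the theorem of Cruz and Tolsa for a large family of kernels.

\begin{theorem}\label{thPotential}
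Let $\Psi$ be a smooth, even, positive function on $\R^d\setminus\{0\}$, homogeneous of degree $0$, and let $d<p<\infty$. There is $\delta>0$ with the following property. Suppose that $\Omega$ is bounded and measurable, that $v\in W^{2,2}_{loc}(\R^d)$ solves $\Delta v=\Psi(D)\chi_\Omega$, and that $v$ agrees a.e.\ on $\Omega$ with a function $\psi\in W^{3,p}_{loc}(\R^d)$. Then $\Omega$ is $C^{1,1-d/p}$, with normal vector in $B^{1-1/p}_{p,p}$, near every point at which it is $\delta$-flat.
\end{theorem}

If $\Omega$ is a uniform domain, the hypothesis says that the even singular integrals $\nabla^2v$ lie in $W^{1,p}(\Omega)$, by \cite{Jon}. For $d=2$ and $\Psi=1$ it says that $\mathcal B\chi_\Omega\in W^{1,p}(\Omega)$. A Reifenberg flat domain with small constant is $\delta$-flat at every boundary point, so its whole boundary is regular. A set of finite perimeter is $\delta$-flat at every point of its reduced boundary.

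Both statements follow from Theorems \ref{thClose} and \ref{thFlat} and Proposition \ref{prBounded} below. Theorem \ref{thClose} allows an unknown $L^2$ density in place of $\chi_\Omega$. This is the situation for equilibrium measures of anisotropic Coulomb energies; see \cite{MMRSV} for explicit solutions and \cite{BX} for the $L^2$ regularity.

The closest earlier arguments are due to Andersson \cite{And1,And2}, who linearized free boundary problems without a maximum principle in the Signorini and $p$-harmonic settings. Aleksanyan \cite{Ale} applied his method to the biharmonic obstacle problem, assuming that the noncoincidence set is an NTA domain. We take from them the idea of normalizing the tangential derivatives by their size. The combination of weighted tails with a Liouville theorem is familiar from nonlocal equations \cite{RS}, and Proposition \ref{prBounded} adapts the argument of \cite{ALS,FS}. What lets us work with arbitrary sets is Lemma \ref{lemGrowth}, which rules out small holes and small islands by energy estimates alone.

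We do not prove that thickness of $\Omega$ implies flatness, as it does for the Laplacian, and we treat the Besov scale only for $n=1$.

The article is organized as follows. Section \ref{secPre} fixes the notation and contains three estimates for the operators involved. In Subsection \ref{secMain} we treat solutions which are nearly one-dimensional, reducing the proof to two claims. These are proved in Subsections \ref{secDecay} and \ref{secPosition}. Subsection \ref{secBesov} deals with Sobolev data, and in Subsection \ref{secLocal} we localize and deduce the theorems above.

\section{Preliminaries}\label{secPre}

\subsection{Notation and standard facts}

{\bf On constants:} We fix $d\geq2$, $N\geq1$ and exponents
$$0<\alpha<1-\frac{1-\alpha}{d}<\beta<\gamma<1 .$$
Unless stated otherwise, implicit constants depend only on these and on the symbols involved. We write $B_r=B(0,r)$, and $|f|_\alpha$ is the H\"older seminorm.

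{\bf On averages:} The mean of $g$ on $B(x,r)$ is $(g)_{x,r}$. We put
$$\norm g_{x,r}=(|g|^2)_{x,r}^{1/2},\qquad [g]_{x,r}=\sup_{R\geq r}\Big(\frac rR\Big)^\gamma\norm g_{x,R}.$$
Then $[g]_{x,R}\leq(R/r)^\gamma[g]_{x,r}$ for $R\geq r$, and
\begin{equation}\label{eqHalf}
[g]_{x,r/2}\leq\max\big\{2^{d/2}\norm g_{x,r},\ 2^{-\gamma}[g]_{x,r}\big\}.
\end{equation}

{\bf On Poincar\'e's inequality:} Set $\norm v_*=\sup_{R\geq1}R^{-1-\gamma}\norm v_{0,R}$. If $v$ vanishes on a fixed proportion of $B_1$, then $\norm v_*\lesssim[\nabla v]_{0,1}$. Let $q=2+2/d$ and $\lambda=1/2-1/q$. If $v$ is nonzero only on a proportion $\delta\leq1/2$ of $B_4$, the Sobolev and H\"older inequalities give $\norm v_{0,4}\lesssim\delta^\lambda\norm{\nabla v}_{0,4}$.

{\bf On multipliers:} Let $S$ be a matrix symbol, smooth off the origin and homogeneous of degree $0$. Then $S(D)$ is a constant plus a Calder\'on--Zygmund convolution operator with smooth kernel \cite{Ste}. If $g\in L^2$ equals a constant $c$ on $B_1$, then
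\begin{equation}\label{eqFar}
\sup_{B_{1/2}}|\nabla S(D)g|\lesssim\int_{|y|>1}\frac{|g-c|}{|y|^{d+1}}\,dy\lesssim[g-c]_{0,1}.
\end{equation}
Together with the $L^2$ bound this yields, for all $g\in L^2$ and all constants $c$,
\begin{equation}\label{eqOsc}
\norm{S(D)g-(S(D)g)_{x,r}}_{x,r}\lesssim[g-c]_{x,r}.
\end{equation}
Also, $S(D)(g\chi_{B_1})$ is bounded on $B_{1/2}$ by $C\norm g_{C^\alpha(B_1)}$.

{\bf On commutators:} If $\varphi\in C_c^\infty$, then
\begin{equation}\label{eqComm}
[\varphi,S(D)]\nabla\quad\text{and}\quad\nabla[\varphi,S(D)]\quad\text{are bounded on }L^2 .
\end{equation}
This follows on the Fourier side from $|S(\xi)-S(\xi')|\max\{|\xi|,|\xi'|\}\lesssim|\xi-\xi'|$ and Young's inequality.

\subsection{A family of elliptic operators}

Let $m(\xi)$ be a real $N\times N$ matrix, smooth for $\xi\neq0$, even, homogeneous of degree $0$, and such that $m(\xi)b\cdot b>0$ for $b\neq0$. The inverse $m^{-1}$ has the same properties. We consider
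$$L=m(D)\Delta .$$
Rotating the coordinates keeps $m$ in a compact family of such symbols. In compactness arguments we may therefore assume that the rotated symbols converge smoothly, and we omit this from the notation.

\begin{definition}
A pair $(u,\Omega)$ is a \emph{solution} in an open set $U$, with datum $f\in C^\alpha(U;\R^N)$, if $u\in W^{2,2}(\R^d;\R^N)$, $\Omega$ is measurable, and
$$u=0\ \text{ a.e. in }U\cap\Omega,\qquad Lu=f\ \text{ a.e. in }U\setminus\Omega .$$
Its \emph{density} is $\rho=f-Lu$. Its \emph{free boundary} $\Gamma$ is the set of $x\in U$ such that both $\Omega$ and $\Omega^c$ have positive measure in every ball centered at $x$.
\end{definition}

Thus $\nabla u$ and $\nabla^2u$ vanish a.e.\ in $U\cap\Omega$, while $\rho$ vanishes a.e.\ in $U\setminus\Omega$. Solutions are preserved by the rescalings $r^{-2}u(x+r\,\cdot)$. We write $\omega(x,r)=\norm{f-(f)_{x,r}}_{x,r}\lesssim r^\alpha|f|_\alpha$.

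For $v\in W^{1,2}_{loc}$ with $[\nabla v]_{0,1}<\infty$ and $\zeta\in W^{1,2}$ with compact support, let
$$\E(v,\zeta)=\sum_j\int\partial_jv\cdot m(D)^*\partial_j\zeta .$$
The second factor is $O(|y|^{-d-1})$ at infinity. Hence $|\E(v,\zeta)|\leq C[\nabla v]_{0,1}\norm\zeta_{W^{1,2}}$, where $C$ depends on the support of $\zeta$. Moreover $\E(v_j,\zeta)\to\E(v,\zeta)$ if $\nabla v_j\to\nabla v$ weakly in $L^2_{loc}$ and $[\nabla v_j]_{0,1}$ is bounded.

For a solution, a vector $\tau$, a constant $c$ and $\zeta$ supported in $U$, Plancherel's theorem gives
\begin{equation}\label{eqWeak}
\E(\partial_\tau u,\zeta)=\int(f-c-\rho)\cdot\partial_\tau\zeta .
\end{equation}
The term containing $\rho$ disappears whenever $\zeta=0$ a.e.\ on $\Omega$.

Fix $\varphi\in C_c^\infty(B_2)$ with $\varphi=1$ on $B_1$.

\begin{lemma}\label{lemCac}
If $|\E(v,\varphi^2v)|\leq a\norm{\varphi v}_{W^{1,2}}$, then
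$$\norm{\nabla v}_{0,1}^2\lesssim a^2+\norm v_{0,4}\norm v_* .$$
For a solution in $B_2$ and $v=\partial_\tau u$ one may take $a=C|\tau|\,\omega(0,2)$.
\end{lemma}

\begin{proof}
Use a smooth cutoff to write $v=v_1+v_2$, with $v_1$ supported in $B_4$ and $v_2=0$ on $B_3$. Put $w=\varphi v$. Outside $B_3$ we have $|m(D)^*\Delta(\varphi w)|\lesssim\norm w_{L^1}|y|^{-d-2}$. Integrating by parts, $|\E(v_2,\varphi w)|\lesssim\norm v_{0,4}\norm v_*$. Next,
$$\E(v_1,\varphi w)=\int\varphi\,m(D)\nabla v_1\cdot\nabla w+\int m(D)\nabla v_1\cdot w\nabla\varphi .$$
The last integral is $O(\norm v_{0,4}\norm w_{W^{1,2}})$, again by parts. In the other one we substitute
$$\varphi\,m(D)\nabla v_1=m(D)\nabla w-m(D)(v_1\nabla\varphi)+[\varphi,m(D)]\nabla v_1 .$$
By ellipticity and \eqref{eqComm},
$$\norm{\nabla w}_{L^2}^2\lesssim(a+\norm v_{0,4})\norm{\nabla w}_{L^2}+\norm v_{0,4}\norm v_* ,$$
which gives the estimate. The last assertion follows from \eqref{eqWeak}, since $\varphi^2\partial_\tau u$ vanishes on $\Omega$.
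\end{proof}

\begin{lemma}\label{lemLiouville}
Suppose that $[\nabla v]_{0,1}<\infty$, that $v=0$ in $\{x_d<0\}$, and that $\E(v,\zeta)=0$ for all $\zeta\in C_c^\infty(\{x_d>0\})$. Then $v=a(x_d)_+$ for some $a\in\R^N$.
\end{lemma}

\begin{proof}
Assume first that $v$ depends only on $x_d$. Since $m$ is even, integrating $m(D)^*\partial_d\zeta$ over horizontal hyperplanes gives the same result as integrating $m(e_d)^T\partial_d\zeta$. So $m(e_d)v''=0$ for $x_d>0$, and we are done.

In general, suppose that $\norm v_{0,R}\lesssim R^s$ for $R\geq1$, with $s\leq1+\gamma$. This holds initially with $s=1+\gamma$. Lemma \ref{lemCac}, rescaled and with $a=0$, gives $\norm{\nabla v}_{0,R}\lesssim R^{s-1}$. Thus each horizontal difference $v(\cdot+h)-v$ satisfies the hypotheses of the lemma and has growth exponent $s-1$. The differences of order $k$ have exponent $1+\gamma-k$, so they vanish when $k$ is large.

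If $v\neq0$, take the largest $k\geq0$ for which some difference of order $k$ is nonzero. That difference depends only on $x_d$, so it equals $a(x_d)_+$ with $a\neq0$. Its growth forces $k=0$.
\end{proof}

\subsection{The tangential excess}

Let $P_e$ be the orthogonal projection onto $e^\perp$. We define
$$X(x,r,e)=[P_e\nabla^2u]_{x,r},$$
where $P_e$ acts on one of the two derivatives and norms of tensors are Euclidean. The excess controls the whole solution, in the following sense.

\begin{lemma}\label{lemStructure}
For a solution in $B(x,r)$ and a unit vector $e$ there is $\kappa\in\R^N$ such that
$$\norm{\nabla^2u-(\kappa\otimes e\otimes e)\chi_{\Omega^c}}_{x,r}+\norm{\rho-m(e)\kappa\,\chi_\Omega}_{x,r}\lesssim X(x,r,e)+\omega(x,r).$$
\end{lemma}

\begin{proof}
Take $e=e_d$. The symbol $|\xi|^2m(\xi)-\xi_d^2m(e)$ vanishes on the $\xi_d$-axis. By Taylor's formula and a partition of unity on the sphere, it equals $\sum_{i<d}\sum_jS_{ij}(\xi)\xi_i\xi_j$, with $S_{ij}$ smooth and homogeneous of degree $0$. Put $g=f-\sum S_{ij}(D)\partial_i\partial_ju$. Then $m(e)\partial_d^2u+\rho=g$, and the two terms on the left live on complementary sets. Hence
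$$m(e)\partial_d^2u=g\chi_{\Omega^c},\qquad\rho=g\chi_\Omega .$$
Choose $\kappa=m(e)^{-1}(g)_{x,r}$ and apply \eqref{eqOsc}.
\end{proof}

\section{The free boundary}\label{secFB}

\subsection{The case of nearly one-dimensional solutions}\label{secMain}

Fix a unit vector $b\in\R^N$; the constants will not depend on it. The distance to the model solution $\frac12b\,((y-x)\cdot e)_+^2$ is measured by
$$\Phi(x,r,e)=\big[\nabla^2u-(b\otimes e\otimes e)\chi_{H_{x,e}}\big]_{x,r}\geq X(x,r,e).$$
If $t=\Phi(x,r,e)+\omega(x,r)$ is small, the vector $\kappa$ of Lemma \ref{lemStructure} satisfies
\begin{equation}\label{eqMeasure}
|\kappa-b|+\norm{\chi_{\Omega^c}-\chi_{H_{x,e}}}_{x,r}\lesssim t .
\end{equation}
To see this, restrict the estimate $\norm{\kappa\chi_{\Omega^c}-b\chi_{H_{x,e}}}_{x,r}\lesssim t$ to $H_{x,e}\cap\Omega$, then to $H_{x,e}\setminus\Omega$, and then to $\Omega^c\setminus H_{x,e}$.

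\begin{theorem}\label{thMain}
There is $\varepsilon>0$ such that the following holds for every solution in $B_2$ with $\Phi(0,1,e_d)+|f|_\alpha\leq\varepsilon$. In the cylinder $Q=\{|x'|<1/4,\ |x_d|<1/4\}$, the set $\Gamma$ is the graph of a $C^{1,\alpha}$ function of $x'$, and $\Omega$ agrees a.e.\ with the region below it. Moreover, $\nabla^2u$ is bounded near the origin.
\end{theorem}

The proof rests on two claims. Both concern a solution in $U$.

\begin{claim}\label{clPosition}
There is $\eta_0>0$ such that, given $\sigma>0$, there is $\varepsilon_1>0$ with the following property. Suppose that $B(x,2r)\subset U$, that
$$\Phi(x,r,e)\leq\eta_0,\qquad X(x,r,e)+r^\alpha|f|_\alpha\leq\varepsilon_1,$$
and that either $x\in\Gamma$ or $\Phi(x,r,e)\leq\varepsilon_1$. Then $\norm{\chi_{\Omega^c}-\chi_{H_{x,e}}}_{x,r}\leq\sigma$, and $|(y-x)\cdot e|\leq\sigma r$ for all $y\in\Gamma\cap B(x,r)$.
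\end{claim}

\begin{claim}\label{clDecay}
There are $\eta\in(0,\eta_0]$ and $M\geq2$ such that, if $B(x,Mr)\subset U$ and $\Phi(x,r,e)\leq\eta$, then some unit vector $e'$ satisfies $|e'-e|\leq CX(x,r,e)$ and
$$X(x,r/2,e')\leq2^{-\beta}X(x,r,e)+C\omega(x,Mr).$$
\end{claim}

\begin{proof}[Proof of Theorem \ref{thMain}]
We choose $\sigma$ small in terms of $\eta$ and $M$, and then $\varepsilon$ much smaller. By Claim \ref{clPosition},
\begin{equation}\label{eqStrip}
|x_d|\leq\sigma\ \text{ on }\Gamma\cap B_1,\qquad\norm{\chi_{\Omega^c}-\chi_{H_{0,e_d}}}_{0,1}\leq\sigma .
\end{equation}
Fix $x\in\Gamma\cap B_{1/2}$, and let $r_k=2^{-k}/(2M)$ and $\nu_0=e_d$. We construct unit vectors $\nu_k=\nu_k(x)$ with $\Phi(x,r_k,\nu_k)\leq\eta$. Write $X_k=X_k(x)=X(x,r_k,\nu_k)$, and let $\kappa_k$ be given by Lemma \ref{lemStructure} for $(x,r_k,\nu_k)$. By \eqref{eqStrip} and \eqref{eqMeasure},
$$X_0\lesssim\varepsilon,\qquad\Phi(x,r_0,\nu_0)+|\kappa_0-b|\lesssim\varepsilon+\sigma^{1/2},$$
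so the construction can start.

Suppose that it has reached step $k$. Claim \ref{clDecay} provides $\nu_{k+1}$, and for $j\leq k$ we have
\begin{equation}\label{eqRecursion}
X_{j+1}\leq2^{-\beta}X_j+C\omega(x,Mr_j),\qquad|\nu_{j+1}-\nu_j|\lesssim X_j .
\end{equation}
Since $\alpha<\beta$, it follows that $X_j\lesssim\varepsilon2^{-j\alpha}$ for $j\leq k+1$. For $j<k$, both $\kappa_j$ and $\kappa_{j+1}$ approximate $\Delta u$ on $B(x,r_{j+1})\setminus\Omega$. This set fills at least a quarter of the ball, by \eqref{eqMeasure}. Hence $|\kappa_{j+1}-\kappa_j|\lesssim\varepsilon2^{-j\alpha}$, and so $|\kappa_k-b|\lesssim\varepsilon+\sigma^{1/2}$. Lemma \ref{lemStructure} and Claim \ref{clPosition} now give
$$\norm{\nabla^2u-(b\otimes\nu_k\otimes\nu_k)\chi_{H_{x,\nu_k}}}_{x,r_k}\lesssim\varepsilon+\sigma^{1/2}.$$
By \eqref{eqHalf}, $\Phi(x,r_{k+1},\nu_k)\leq2^{-\gamma}\eta$. Replacing $\nu_k$ by $\nu_{k+1}$ changes $\Phi$ by $O(\varepsilon^{1/2})$, and the induction is complete. In particular $\nu(x)=\lim\nu_k(x)$ exists, and $|\nu_k(x)-e_d|\lesssim\varepsilon$ for all $k$.

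Let $x,y\in\Gamma\cap B_{1/2}$. Then $|x_d-y_d|\leq|x-y|/10$. This follows from Claim \ref{clPosition} if $r_{k+1}\leq|x-y|<r_k$ for some $k$, and from \eqref{eqStrip} if $|x-y|\geq r_0$. The complement of $\Gamma$ is the disjoint union of two open sets, one in which $\Omega$ is null and one in which $\Omega^c$ is null. By \eqref{eqStrip}, the top of $Q$ lies in the first and the bottom lies in the second. Thus each vertical segment of $Q$ meets $\Gamma$ exactly once. So $\Gamma\cap Q$ is a Lipschitz graph and $\Omega$ is the region below it.

Since $X_k\to0$, Claim \ref{clPosition} applies at $(x,r_k,\nu_k)$ with arbitrarily small $\sigma$ when $k$ is large. Therefore the graph is differentiable at $x$, with normal $\nu(x)$.

For unit vectors $e,e'$ we have pointwise
$$|P_ee'|\,|\partial_{e'}\nabla u|\leq|P_e\nabla^2u|+|P_{e'}\nabla^2u| .$$
If $|x-y|<r_k$, apply this on $B(y,r_k)$ with $e=\nu_k(x)$ and $e'=\nu_k(y)$. There $\norm{\partial_{e'}\nabla u}_{y,r_k}\gtrsim1$, so $|\nu_k(x)-\nu_k(y)|\lesssim X_k(x)+X_k(y)$. Consequently
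\begin{equation}\label{eqNormal}
|\nu(x)-\nu(y)|\lesssim\sum_{j\geq k}\big(X_j(x)+X_j(y)\big)\lesssim2^{-k\alpha},
\end{equation}
and $\nu$ is H\"older continuous with exponent $\alpha$.

Finally, $[\nabla^2u]_{x,r}\lesssim1$ for $x\in\Gamma\cap B_{1/2}$ and $r\leq r_0$. If $y$ is near the origin, above the graph and at distance $t$ from it, then $[\nabla^2u]_{y,t}\lesssim1$. Formula \eqref{eqRep} below, applied in $B(y,t)$ where $\rho=0$, bounds $\nabla^2u$ near $y$ by a constant.
\end{proof}

\subsection{Decay of the excess}\label{secDecay}

\begin{proof}[Proof of Claim \ref{clDecay}]
We normalize $x=0$, $r=1$, $e=e_d$, and write $X=X(0,1,e_d)$. We will take $\eta=j^{-d}$ and $M=j$ for a large integer $j$. If $X=0$ or $\omega(0,M)>\eta X$, the choice $e'=e$ works. In the remaining case we show that, for some large $j$, one can always achieve $|e'-e|\leq jX$ and $X(0,1/2,e')\leq2^{-\beta}X$.

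Otherwise, for every large $j$ there is a counterexample $(u_j,\Omega_j)$ in $B_j$, with excess $\varepsilon_j>0$. Passing to a subsequence, we may suppose that $b$ is fixed. For each fixed $R$ we have $\omega_j(0,R)=o(\varepsilon_j)$. By \eqref{eqMeasure} and Poincar\'e's inequality,
$$\chi_{\Omega_j^c}\to\chi_{\{x_d>0\}}\ \text{ in }L^2_{loc},\qquad u_j\to\tfrac12b\,(x_d)_+^2\ \text{ in }W^{2,2}_{loc}.$$
For $i<d$, let $v_j^i=\partial_iu_j/\varepsilon_j$. These functions vanish on $\Omega_j\cap B_j$ and satisfy $[\nabla v^i_j]_{0,1}\leq1$. Along a subsequence they converge in $L^2_{loc}$, and weakly in $W^{1,2}_{loc}$, to functions $v^i$ vanishing in $\{x_d<0\}$.

Let $\zeta\in C_c^\infty(\{x_d>0\})$. Choose a smooth bounded function $h$, with bounded derivative, such that $h(0)=0$ and $h(x_d)=1$ near the support of $\zeta$. Then $\zeta_j=\zeta\,h(b\cdot\partial_du_j)$ vanishes on $\Omega_j$ and tends to $\zeta$ in $W^{1,2}$. By \eqref{eqWeak}, $\E(v_j^i,\zeta_j)\to0$. Thus $\E(v^i,\zeta)=0$, and Lemma \ref{lemLiouville} gives $v^i=a_i(x_d)_+$.

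Next we check that $a_i$ is parallel to $b$. Let $\kappa_j\to b$ be the vectors given by Lemma \ref{lemStructure} in $B_1$. Given $c\perp b$, choose $c_j\perp\kappa_j$ with $c_j\to c$. By that lemma, $g_j=c_j\cdot\partial_du_j/\varepsilon_j$ is bounded in $W^{1,2}(B_1)$. A weak limit $g$ vanishes in the lower half-ball and satisfies $\partial_ig=\partial_d(c\cdot v^i)=c\cdot a_i$ in the upper one. Since the trace of $g$ on $\{x_d=0\}$ is zero, $c\cdot a_i=0$. Hence $a_i=\mu_ib$ for some real numbers $\mu_i$.

The vectors $\tau_j^i=e_i-\varepsilon_j\mu_ie_d$ form an asymptotically orthonormal basis of $(e'_j)^\perp$, where $e'_j$ is a unit vector with $|e'_j-e_d|=O(\varepsilon_j)$. The functions
$$z_j^i=\partial_{\tau_j^i}u_j/\varepsilon_j=v_j^i-\mu_i\partial_du_j$$
tend to zero in $L^2_{loc}$, and $\norm{z^i_j}_*$ is bounded. By Lemma \ref{lemCac}, the family $z_j=(z_j^i)_{i<d}$ satisfies $\norm{\nabla z_j}_{0,R}\to0$ for each fixed $R$. For all $R\geq1$ we also have
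$$\norm{\nabla z_j}_{0,R}\leq R^\gamma+|\mu|(1+j^{-d}R^\gamma).$$
Use the first estimate for $R\leq R_0$ and the second for $R>R_0$, and then let $R_0\to\infty$. We obtain
$$\limsup_j\frac{X(0,1/2,e'_j)}{\varepsilon_j}\leq2^{-\gamma}<2^{-\beta},$$
which is a contradiction.
\end{proof}

\subsection{Holes and islands}\label{secPosition}

Put $Z(x,r)=[\nabla^2u]_{x,r}+r^\alpha|f|_\alpha$.

\begin{lemma}\label{lemGrowth}
If $x\in\Gamma$ and $B(x,8r)\subset U$, then
$$r^{-1}|(\nabla u)_{x,r}|+|(\rho)_{x,r}|\lesssim Z(x,r).$$
\end{lemma}

\begin{proof}
We prove the following for a large constant $K$, whenever $B(y,4r)\subset U$.
\begin{itemize}
\item[(i)] If $|(\rho)_{y,r}|>KZ(y,r)$, then $\Omega$ has density $1$ at $y$.
\item[(ii)] If $|(\nabla u)_{y,r}|>KrZ(y,r)$, then $\Omega$ has density $0$ at $y$.
\end{itemize}
This is enough. The means are continuous in $y$, and $Z(y,r)\lesssim Z(x,r)$ for $y$ near $x$. So if the lemma failed with a large enough constant, one of the two conditions would hold throughout a neighborhood of $x$. Lebesgue's theorem would then give $x\notin\Gamma$. Below we normalize $y=0$ and $r=1$, and write $Z=Z(0,1)$.

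\emph{Proof of (i).} By \eqref{eqOsc}, the $L^2$ mean oscillation of $\rho=f-m(D)\Delta u$ on $B_4$ is $O(Z)$. Since $\rho=0$ off $\Omega$, the proportion $\delta$ of $B_4$ occupied by $\Omega^c$ satisfies
\begin{equation}\label{eqHoles}
\delta^{1/2}\lesssim Z/|(\rho)_{0,1}| .
\end{equation}
Lemma \ref{lemCac} and Poincar\'e's inequality, applied to all the first derivatives of $u$, give
$$\norm{\nabla^2u}_{0,1}\lesssim\delta^{\lambda/2}[\nabla^2u]_{0,1}+|f|_\alpha .$$
If $K$ is large, \eqref{eqHalf} yields
$$[\nabla^2u]_{0,1/2}\leq2^{-\gamma}[\nabla^2u]_{0,1}+C|f|_\alpha .$$
Moreover, $|(\rho)_{0,1/2}-(\rho)_{0,1}|\lesssim Z$. We iterate these two estimates. As $\alpha<\gamma$, induction shows that $Z(0,2^{-k})\lesssim2^{-k\alpha}Z$ and $|(\rho)_{0,2^{-k}}|\geq|(\rho)_{0,1}|/2$ for all $k$, provided that $K$ is large. Now \eqref{eqHoles} at these scales proves (i).

\emph{Proof of (ii).} Suppose that $\Omega$ occupies a proportion $\delta\leq1/2$ of $B_1$. As before, $\rho$ has oscillation $O(Z)$ on $B_1$. It vanishes on half of the ball, so $\norm\rho_{0,1}\lesssim Z$. With $c=f(0)$, it follows from \eqref{eqOsc} that $[Lu-c]_{0,1}\lesssim Z$.

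We have $\nabla^2u=T(Lu)$, where $T$ has symbol $|\xi|^{-2}(\xi\otimes\xi)\,m(\xi)^{-1}$. Split
$$Lu=-\rho\chi_{B_1}+(f-c)\chi_{B_1}+g ,$$
so that $g=c$ on $B_1$. On $B_{1/2}$, the transform of the middle term is bounded by $CZ$. There $\nabla Tg$ is $O(Z)$ by \eqref{eqFar}, and $Tg$ is $O(Z)$ in $L^2$ because the remaining terms are. Therefore
\begin{equation}\label{eqRep}
\nabla^2u=-T(\rho\chi_{B_1})+h\ \text{ on }B_{1/2},\qquad\norm h_{L^\infty(B_{1/2})}\lesssim Z .
\end{equation}
Take $\zeta\in C_c^\infty(B_{1/2})$ with $\zeta=1$ on $B_{1/4}$. The trace of \eqref{eqRep} gives
$$\zeta\Delta u=-m^{-1}(D)(\zeta\rho)+h_1,\qquad h_1=\zeta\operatorname{tr}h-[\zeta,m^{-1}(D)](\rho\chi_{B_1}).$$
By \eqref{eqComm} and Sobolev's inequality, $\norm{h_1}_{L^q}\lesssim Z$. We pair this identity with $\zeta\rho$. The left side contributes nothing, since $\Delta u=0$ on $\Omega$ and $\rho=0$ off $\Omega$. Ellipticity and H\"older's inequality give $\norm{\zeta\rho}_{L^2}\lesssim\delta^\lambda Z$.

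On $B_{1/8}$ the function $T((\chi_{B_1}-\zeta)\rho)$ is bounded by $CZ$. Returning to \eqref{eqRep}, we get
$$\norm{\nabla^2u}_{0,t}\lesssim(1+t^{-d/2}\delta^\lambda)Z\qquad\text{for }0<t\leq1 .$$
So we can fix a small $\theta$, and then $\delta_0>0$, such that
\begin{equation}\label{eqIslands}
\delta\leq\delta_0\quad\Longrightarrow\quad Z(0,\theta)\leq\theta^{-1/2}Z .
\end{equation}
Since $\nabla u=0$ on $\Omega$, Poincar\'e's inequality gives, for $r\leq1$,
$$|(\nabla u)_{0,r}|\Big(\frac{|\Omega\cap B_r|}{|B_r|}\Big)^{1/2}+|(\nabla u)_{0,\theta r}-(\nabla u)_{0,r}|\lesssim_\theta rZ(0,r).$$
For large $K$, induction with \eqref{eqIslands} now shows that $\theta^kZ(0,\theta^k)\leq\theta^{k/2}Z$ and $|(\nabla u)_{0,\theta^k}|\geq|(\nabla u)_{0,1}|/2$ for all $k$. The proportion of $\Omega$ in $B_{\theta^k}$ is thus $O(\theta^k/K^2)$, which proves (ii).
\end{proof}

\begin{proof}[Proof of Claim \ref{clPosition}]
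Normalize $x=0$, $r=1$ and $e=e_d$. Consider a sequence of solutions satisfying the hypotheses with $\varepsilon_1\to0$. It is enough to verify the conclusions along a subsequence.

By Lemma \ref{lemStructure} in $B_2$ and \eqref{eqMeasure}, we may assume that $u_j\to u_\infty$ weakly in $W^{2,2}(B_2)$, that $\chi_{\Omega_j^c}\to g$ weakly in $L^2(B_2)$, and that $\kappa_j\to\kappa$. Here $0\leq g\leq1$,
$$|\kappa-b|+\norm{g-\chi_{\{x_d>0\}}}_{0,2}\lesssim\eta_0,\qquad\nabla^2u_\infty=(\kappa\otimes e_d\otimes e_d)\,g .$$
The gradients converge strongly in $L^2$, so $(1-g)\nabla u_\infty=0$. The horizontal derivatives of $u_\infty$ are constant and vanish on a set of positive measure. Hence $u_\infty$ and $g$ depend only on $x_d$.

The function $\kappa\cdot u_\infty'$ is nondecreasing, so its zero set is an interval $J$. We have $g=0$ a.e.\ on $J$ and $g=1$ a.e.\ off $J$. In particular $\chi_{\Omega_j^c}\to g$ strongly. If $\eta_0$ is small, $J$ begins to the left of $-3/2$ and ends at a point $t_0$ with $|t_0|<1/10$. Therefore, in $B_{3/2}$,
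$$u_j\to\tfrac12\kappa\,(x_d-t_0)_+^2\ \text{ in }W^{2,2},\qquad\rho_j\to m(e_d)\kappa\,\chi_{\{x_d<t_0\}}\ \text{ in }L^2 .$$

Let $y_j\in\Gamma_j\cap B_1$ converge to $y$. We apply Lemma \ref{lemGrowth} at $y_j$ with a small radius $s$, and let $j\to\infty$. If $y_d>t_0$ we obtain $(y_d-t_0)/s\lesssim1$. If $y_d<t_0$ we obtain $|m(e_d)\kappa|\lesssim(s/(t_0-y_d))^\gamma$. Both are false for small $s$, so $y_d=t_0$.

Finally, $t_0=0$. This follows from the previous paragraph if $0\in\Gamma_j$, and from \eqref{eqMeasure} if $\Phi_j(0,1,e_d)\to0$. Both conclusions then hold for large $j$.
\end{proof}

\subsection{The case of Sobolev data}\label{secBesov}

\begin{proposition}\label{prBesov}
In Theorem \ref{thMain}, suppose also that $f\in W^{1,p}(B_1)$ with $\alpha=1-d/p$. Then $\nu\in B^{1-1/p}_{p,p}(\Gamma\cap Q)$.
\end{proposition}

\begin{proof}
Let $s=1-1/p$, so that $0<s<\beta$, and put $\omega_k(x)=\omega(x,Mr_k)$. By \eqref{eqRecursion},
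$$X_k(x)\lesssim Y_k(x):=2^{-k\beta}+\sum_{j<k}2^{-(k-j)\beta}\omega_j(x).$$
We integrate with respect to surface measure on $\Gamma\cap Q$. By \eqref{eqNormal} and the discrete Hardy inequalities,
$$\iint\frac{|\nu(x)-\nu(y)|^p}{|x-y|^{d-1+sp}}\lesssim1+\sum_kr_k^{-sp}\int\Big(\sum_{j\geq k}Y_j\Big)^p\lesssim1+\sum_kr_k^{1-p}\int\omega_k^p .$$
Let $g$ be the square root of the Hardy--Littlewood maximal function of $|\nabla f|^2\chi_{B_1}$. Since $p>2$, we have $g\in L^p$. Poincar\'e's inequality gives $\omega_k(x)\lesssim r_k\,g(x+te_d)$ for $r_{k+1}<t\leq r_k$. Hence
$$r_k^{1-p}\omega_k(x)^p\lesssim\int_{r_{k+1}}^{r_k}g(x+te_d)^p\,dt .$$
Summing in $k$ and integrating over the graph, we get at most $C\norm g_{L^p}^p$.
\end{proof}

\subsection{Arbitrary sets: localization}\label{secLocal}

We call a solution \emph{regular at $x$} if the following hold near $x$: the set $\Omega$ is $C^{1,\alpha}$, the Hessian of $u$ is bounded, and the normal is in $B^{1-1/p}_{p,p}$ in case $f\in W^{1,p}$ with $\alpha=1-d/p$. We first remove the smallness of the datum and of the tails from Theorem \ref{thMain}.

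\begin{theorem}\label{thClose}
Given $\Lambda$, there is $\varepsilon_2>0$ such that a solution in $B_1$ is regular at the origin whenever, for some unit vectors $b$ and $e$,
$$\norm u_{W^{2,2}(\R^d)}+|f|_\alpha\leq\Lambda,\qquad\norm{u-\tfrac12b\,(x\cdot e)_+^2}_{L^2(B_1)}\leq\varepsilon_2 .$$
\end{theorem}

\begin{proof}
Take a sequence with $\varepsilon_2\to0$. We may assume that $u_j\to u_\infty=\frac12b(x_d)_+^2$ strongly in $W^{1,2}(B_1)$ and weakly in $W^{2,2}(B_1)$. In this proof constants may depend on $\Lambda$.

Let $R\leq1/4$. Lemma \ref{lemCac} gives $\limsup_j\norm{P_{e_d}\nabla^2u_j}_{0,R}\lesssim R^\alpha$, and hence $\limsup_jX_j(0,R,e_d)\lesssim R^\alpha$. By Lemma \ref{lemStructure},
$$\norm{\nabla^2u_j-(\kappa_j\otimes e_d\otimes e_d)\chi_{\Omega_j^c}}_{0,R}\lesssim R^\alpha+o(1).$$
The measure of $\Omega_j$ in the upper half-ball tends to zero, because $u_\infty\neq0$ there. Averaging over that half-ball gives $|\kappa_j-b|\lesssim R^\alpha+o(1)$. For small $R$, averaging over the lower half-ball then shows that $\Omega_j^c$ occupies a proportion $O(R^\alpha)+o(1)$ of it. Therefore
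$$\limsup_j\norm{\nabla^2(u_j-u_\infty)}_{0,R}\lesssim R^{\alpha/2}.$$
For $R$ bounded away from zero the norm on the left is uniformly bounded. So $\limsup_j\Phi_j(0,\theta,e_d)\lesssim\theta^{\alpha/2}$. For a small fixed $\theta$ and large $j$, Theorem \ref{thMain} and Proposition \ref{prBesov} apply to $\theta^{-2}u_j(\theta\,\cdot)$.
\end{proof}

When the density is bounded and nondegenerate, a hypothesis on the set alone suffices.

\begin{theorem}\label{thFlat}
Given $c>0$, there is $\delta>0$ with the following property. Consider a solution near $x$ such that, for some unit vector $b$, we have $|\rho|\leq1$ and $\rho\cdot b\geq c$ a.e.\ on $\Omega$ near $x$. If $\Omega$ is $\delta$-flat at $x$, the solution is regular at $x$.
\end{theorem}

\begin{proof}
Suppose that for every $j$ there is a counterexample which is $1/j$-flat at its base point $x$. Choose a radius $r_j$ at which the flatness is less than $1/j$; it can be taken as small as we wish. Rescale by $s_j=j^{-1/(2d)}r_j$ and rotate. We obtain solutions $(u_j,\Omega_j)$ in $B_j$, with $|f_j|_\alpha\to0$ and $\chi_{\Omega_j^c}\to\chi_{\{x_d>0\}}$ in $L^1_{loc}$.

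We may also arrange that $[\nabla^2u_j]_{0,1}\lesssim1$. Indeed, before rescaling, $[Lu-f(x)]_{x,R}\leq2$ for all $R$ below some $R_j>0$. By \eqref{eqOsc}, $\nabla^2u$ has oscillation $O(1)$ on those balls, and it vanishes on a third of $B(x,s_j)$. So $\norm{\nabla^2u}_{x,R}\lesssim1+\log(R/s_j)$ for $s_j\leq R\leq R_j$. For $R\geq R_j$ this norm is bounded by a constant independent of $s_j$, which is at most $(R/s_j)^\gamma$ if $r_j$ is small enough.

Pass to a subsequence so that $u_j\to u_\infty$ weakly in $W^{2,2}_{loc}$, $\rho_j\to\rho_\infty$ weakly in $L^2_{loc}$, and the vectors $b$ converge. In the lower half-space $u_\infty=0$ and $|\rho_\infty|\geq c$, while $\rho_\infty=0$ in the upper one. By \eqref{eqWeak},
$$\E(\partial_iu_\infty,\zeta)=-\int\rho_\infty\cdot\partial_i\zeta\qquad\text{for }1\leq i\leq d .$$
Lemma \ref{lemLiouville} gives $\partial_iu_\infty=a_i(x_d)_+$. By the symmetry of the Hessian, $u_\infty=\frac12a_d(x_d)_+^2$. Here $a_d\neq0$, since $\partial_d\rho_\infty\neq0$.

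Take $\zeta\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. Then $(\zeta u_j,\Omega_j)$ is a solution in $B_1$, with datum $f_j-L((1-\zeta)u_j)$. The added term is uniformly Lipschitz in $B_1$ by \eqref{eqFar}, and $\zeta u_j$ is bounded in $W^{2,2}(\R^d)$. For large $j$, Theorem \ref{thClose} applies to $\zeta u_j/|a_d|$. This is a contradiction.
\end{proof}

The last ingredient requires no flatness.

\begin{proposition}\label{prBounded}
Consider a solution in $U$ with locally bounded density. Let $S$ be smooth and homogeneous of degree $0$. If $g=S(D)Lu$ vanishes a.e.\ on $U\cap\Omega$, then $g\in L^\infty_{loc}(U)$.
\end{proposition}

\begin{proof}
Let $x$ range over a compact subset of $U$, fix a small $r_0$, and allow constants to depend on the solution. Put $r_k=2^{-k}r_0$, $g_k=(g)_{x,r_k}$ and $t_k=[Lu-f(x)]_{x,r_k}$, so that $t_k\lesssim1$. Let $\delta_k$ be the proportion of $B(x,r_k)$ occupied by $\Omega$. From \eqref{eqOsc} and $Lu=f-\rho$ we get
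$$\delta_k^{1/2}|g_k|+|g_{k+1}-g_k|\lesssim t_k,\qquad\norm{Lu-f(x)}_{x,r_k}\lesssim\delta_k^{1/2}+r_k^\alpha .$$
By \eqref{eqHalf}, there is $K$ such that $|g_k|\geq K$ implies $t_{k+1}\leq2^{-\gamma}t_k+Cr_k^\alpha$. Along any run of consecutive indices with $|g_k|\geq K$, the sum of the $t_k$ is therefore bounded, and so is the variation of $g_k$. Hence $\sup_k|g_k|\lesssim1$. Lebesgue's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thSystems}]
Take $\zeta\in C_c^\infty(U)$ equal to $1$ near $x$, and set
$$m(\xi)=|\xi|^{-2k}A(\xi),\qquad u=\Delta^{k-1}(\zeta w).$$
Then $Lu=A(\partial)(\zeta w)$, and all the derivatives of $w$ of order at most $2k$ vanish a.e.\ on $\Omega$. So $(u,\Omega)$ is a solution near $x$, with datum $F$ and density $F\chi_\Omega$. We have $\nabla^{2k}(\zeta w)=S(D)Lu$ for a smooth symbol $S$ of degree $0$, and Proposition \ref{prBounded} shows that this function is bounded near $x$. If $F(x)\neq0$, multiply $w$ by a constant so that $|F(x)|=1/2$. Theorem \ref{thFlat} then applies with $b=2F(x)$ and $c=1/4$.
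\end{proof}

\begin{proof}[Proof of Theorem \ref{thPotential}]
Let $N=1$, $m=1/\Psi$ and $\alpha=1-d/p$. Take $\zeta\in C_c^\infty$ equal to $1$ near $x$, and put $u=\zeta(\psi-v)$. The function $\Delta(\zeta v)-\Psi(D)\chi_\Omega$ belongs to $L^2$ and vanishes near $x$. Hence $L(\zeta v)-\chi_\Omega$ is smooth near $x$. Also $L(\zeta\psi)\in W^{1,p}$. Thus $Lu=f-\chi_\Omega$ near $x$, with $f\in W^{1,p}$, and $u=0$ a.e.\ on $\Omega$. Theorem \ref{thFlat} applies with $c=1$.
\end{proof}

\end{document}
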